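\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\GD}{\Gamma_D}
\newcommand{\GN}{\Gamma_N}
\newcommand{\dn}{\partial_\nu}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Uniqueness and non-uniqueness for the inverse boundary value problem with data on disjoint sets in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dirichlet data for the Schr\"odinger equation in a simply connected plane domain are imposed on a finite union of arcs $\GD$, and Neumann data are measured on another, $\GN$. We characterize when these measurements determine the potential, both in $L^p$, $1<p<2$, and in $C^\infty$. Two arbitrarily short arcs with a common endpoint determine every smooth potential among smooth ones, but determine none in $C^k$ for finite $k$. A conductivity is determined if and only if the two sets overlap or their closures cover the boundary.
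\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded simply connected domain with smooth boundary, and let $q\in L^p(\Omega)$, $p>1$, be complex valued. Call $q$ \emph{admissible} if the Dirichlet problem for $\Delta+q$ is uniquely solvable. Its Dirichlet-to-Neumann map $\Lambda_q$ sends the boundary value of a solution to the normal derivative. Suppose that inputs can be applied only on an open set $\GD\subset\partial\Omega$ and that outputs can be read only on an open set $\GN\subset\partial\Omega$. The partial data problem asks whether
\begin{equation}\label{data}
\Lambda_{q_1}f=\Lambda_{q_2}f\ \text{ on }\GN\qquad\text{for all }f\in C_0^\infty(\GD)
\end{equation}
forces $q_1=q_2$. We answer this question for every $q_1$ and every pair of finite unions of arcs. The main interest is in disjoint sets.

For full data, uniqueness goes back to Bukhgeim \cite{Buk}. It was extended to $L^p$ with $p>2$ in \cite{BIY}, and to $p>4/3$ by Bl{\aa}sten, Tzou and Wang \cite{BTW}, whose paper is our starting point. C\^arstea and Wang \cite{CW} and Feizmohammadi \cite{Fei} recently reached all $p>1$. For $\GD=\GN$, uniqueness is due to Imanuvilov, Uhlmann and Yamamoto \cite{IUY10}. See \cite{GT} for Riemann surfaces and \cite{IY} for potentials in $W^{1,p}$, $p>2$.

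Much less is known for disjoint sets, a case listed among the open problems in the survey of Kenig and Salo \cite{KS}. The closest result is that of Imanuvilov, Uhlmann and Yamamoto \cite{IUY11}. They proved uniqueness for $C^{2+\alpha}$ potentials when each set consists of two arcs and the four arcs alternate. In the other direction, Daud\'e, Kamran and Nicoleau \cite{DKN1,DKN2} found a gauge invariance for disjoint data. They also built counterexamples on cylinders from isospectral potentials of one variable, with $\GD$ and $\GN$ on different ends. To our knowledge the basic case of two adjacent arcs was open, even for complementary arcs and smooth coefficients. For the wave equation, sets with touching closures were treated by Lassas and Oksanen \cite{LO}.

We do not use stationary phase. We concentrate the Dirichlet data at a point $a\in\overline{\GD}$ and obtain solutions with a pole at $a$. These solutions, together with those having a pole at $b\in\overline{\GN}$, give a Laurent-type expansion of the Green function. Taking one factor of each term from $q_1$ and the other from $q_2$ produces a kernel which solves the first equation in one variable and the second in the other. It is defined on half of $\Omega\times\Omega$. When the available pairs $(a,b)$ give enough halves, the kernels fit together and must equal both Green functions. A mixed Green kernel is also the central object of Chen, Jiang, Liu and Tao \cite{CJLT}, who continue it by local arguments for full data in dimensions three and higher. Our solutions with poles are boundary versions of the formal powers of Bers \cite{Bers}, and we obtain their asymptotics by the method of Kondrat'ev \cite{Kon}.

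The counterexamples come from the twice iterated Moutard transformation. This transformation is classical; see \cite{AN,TT}, and \cite{GN} for conductivities. What we add is a choice of generating solutions for which it preserves the partial data of an arbitrary potential.

The authors of \cite{BTW} stress the connection between this inverse problem and unique continuation. For touching arcs the connection is direct. Two of the mixed kernels agree at the common endpoint to an order limited by the smoothness of the potentials, and strong unique continuation applies when this order is infinite. This explains why the answers in $C^\infty$ and in $C^k$ differ. Multiply connected domains are not treated here.

\section{Main results}

The following \emph{standing assumptions} hold throughout. The domain $\Omega$ is as above, $1<p<2$, all potentials are admissible elements of $L^p(\Omega)$, and $\GD,\GN$ are nonempty finite unions of open arcs. We say that $q_1$ is \emph{determined in} a class of potentials if \eqref{data} implies $q_2=q_1$ for every $q_2$ in that class.

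\begin{definition}\label{geomDef}
The sets $\GD,\GN$ \emph{interlace} if there are distinct points $a_1,b_1,a_2,b_2$, in this cyclic order, with $a_i\in\GD$ and $b_i\in\GN$. Overlapping sets always interlace.

If the sets do not interlace, there are smallest disjoint open arcs $I\supset\GD$ and $J\supset\GN$. Each of the two components of $\partial\Omega\setminus(I\cup J)$ is either a point, called a \emph{contact}, or a closed arc, called a \emph{gap}. The contacts are the points of $\overline{\GD}\cap\overline{\GN}$.
\end{definition}

\begin{definition}\label{excDef}
Let $a\ne b$ be boundary points. A potential $q$ is \emph{exceptional} for $\{a,b\}$ if $(\Delta+q)u=0$ has a nonzero solution $u\in C(\overline\Omega\setminus\{a,b\})$ which vanishes on $\partial\Omega\setminus\{a,b\}$ and satisfies
\[
\abs{u(z)}\le C\Big(\frac{\abs{z-b}}{\abs{z-a}}\Big)^\tau\qquad\text{for some }\tau\in\Z+\tfrac12 .
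\]
In other words, $u$ has a pole at one of the points and a zero of higher order at the other.
\end{definition}

\begin{theorem}\label{LpThm}
Let the standing assumptions hold.
\begin{enumerate}
\item If $\GD,\GN$ interlace, every potential is determined in $L^p$.
\item If they do not interlace and have at most one contact, no potential is determined in $L^p$.
\item If they do not interlace and have two contacts $a,b$, a potential is determined in $L^p$ if and only if it is not exceptional for $\{a,b\}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{smoothThm}
A potential $q\in C^\infty(\overline\Omega)$ is determined in $C^\infty(\overline\Omega)$ if and only if $\GD,\GN$ interlace or their closures meet. If they do not interlace and have exactly one contact, then $q$ is not determined in $C^k(\overline\Omega)$ for any finite $k$.
\end{theorem}

In every case of non-uniqueness we construct a non-constant analytic curve of potentials through $q$ with the same data. The curve can be chosen real if $q$ is real.

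By a \emph{conductivity} we mean a function $\gamma\in W^{2,p}(\Omega)$ which is positive on $\overline\Omega$. Its potential is $q=-\Delta\sqrt\gamma/\sqrt\gamma$. Its data are the currents $\Lambda_\gamma f=\gamma\dn u$ on $\GN$, where $\nabla\cdot(\gamma\nabla u)=0$ and $u|_{\partial\Omega}=f\in C_0^\infty(\GD)$. For disjoint sets these data are invariant under the \emph{gauge} (compare \cite{DKN2})
\begin{equation}\label{gauge}
\gamma\mapsto m^2\gamma,\qquad \nabla\cdot(\gamma\nabla m)=0,\quad m>0,\quad m|_{\GD}=c,\quad m|_{\GN}=1/c,
\end{equation}
where $c$ is a constant. In the next theorem no boundary values of $\gamma$ are assumed known.

\begin{theorem}\label{condThm}
A conductivity is determined by its data if and only if
\begin{equation}\label{cover}
\GD\cap\GN\ne\emptyset\qquad\text{or}\qquad\overline{\GD}\cup\overline{\GN}=\partial\Omega .
\end{equation}
For disjoint sets, it is determined up to the gauge \eqref{gauge} if and only if the sets interlace or have two contacts. Within the class of smooth conductivities the same holds with ``at least one contact'' in place of ``two contacts''.
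\end{theorem}

The last statement of this section describes the exceptional potentials. It is proved in Section~\ref{excSection}.

\begin{proposition}\label{excProp}
Fix $a\neq b$ on $\partial\Omega$. The potential of a conductivity is never exceptional. The non-exceptional potentials form an open dense set in $L^p(\Omega)$. There exist smooth real admissible potentials which are exceptional.
\end{proposition}

\section{Notation and solutions with boundary poles}

The problem is invariant under conformal maps if $q\,dx$ is transported as a measure, so we take $\Omega$ to be the unit disc in $\C$.

We use some standard elliptic theory. The space $W^{2,p}(\Omega)$ is an algebra, it embeds compactly in $C(\overline\Omega)$, and its elements have normal derivatives in $L^p(\partial\Omega)$. For $f\in C(\partial\Omega)$ there is a unique solution $P_qf\in C(\overline\Omega)$ of $(\Delta+q)u=0$ with boundary value $f$, and
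\begin{equation}\label{poisson}
\norm{P_qf}_\infty\le C\norm f_\infty .
\end{equation}
A continuous solution is locally in $W^{2,p}$ up to any open arc on which its boundary value is smooth, and it is smooth there if $q$ is. The Dirichlet Green function $G_q(z,w)$ of $-\Delta-q$ is symmetric and is continuous for $z\ne w$. For two potentials we write $P_j$, $G_j$ and so on.

We also use unique continuation for $L^p$ potentials, $p>1$ \cite{ABG}: a $W^{2,p}_{\rm loc}$ solution on a connected open set which vanishes on a nonempty open subset vanishes identically. After extension by zero, the same follows for a solution with zero Cauchy data on a boundary arc.

For continuous $f,g$ on $\partial\Omega$ with disjoint supports put
\[
\Lambda_q(f,g)=\int_{\partial\Omega}g\,\dn P_qf\,ds .
\]
This form is symmetric. It is continuous in the supremum norms as long as the supports stay a fixed distance apart. To treat potentials and conductivities together we use the following weakening of \eqref{data}.

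\begin{definition}\label{matchDef}
Let $m$ be positive and continuous on $\partial\Omega$. We say that $q_1,q_2$ \emph{match with multiplier $m$} if
\[
\Lambda_{q_1}(f,g)=\Lambda_{q_2}(mf,mg)
\]
whenever $f,g$ are continuous and have disjoint compact supports in $\GD$ and $\GN$, respectively.
\end{definition}

This condition is unchanged when $\GD$ and $\GN$ are interchanged. Equality \eqref{data} implies it with $m=1$. If two conductivities have the same data, the substitution $u\mapsto\sqrt{\gamma_j}\,u$ shows that their potentials match with $m=\sqrt{\gamma_2/\gamma_1}$.

Given boundary points $a\ne b$, let $\zeta=t+i\theta$ be the conformal map of $\Omega$ onto the strip $\Sigma=\R\times(0,\pi)$ with
\[
t(z)=\log\frac{\abs{z-b}}{\abs{z-a}} .
\]
Thus $a$ is the end $t=+\infty$ and $b$ is the end $t=-\infty$. The equation becomes $(\Delta+V)u=0$ with $V=q\abs{dz/d\zeta}^2$. Since $\abs{dz/d\zeta}$ is comparable to $e^{-\abs t}$,
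\begin{equation}\label{Vdecay}
e^{\kappa\abs t}V\in L^p(\Sigma),\qquad \kappa=2-2/p\in(0,1).
\end{equation}
In particular $V\in L^1\cap L^p$. Note that if $a\in\overline{\GD}$, then $\GD$ contains at least one side of the strip for all large $t$, because $\GD$ is a finite union of arcs.

\begin{definition}
A \emph{Dirichlet solution} is a continuous solution of $(\Delta+V)u=0$, defined for $t$ in some interval, which vanishes on the sides $\theta=0,\pi$. For $n\ge0$, let $E^+(n)$ be the space of Dirichlet solutions on $\Sigma$ which are bounded as $t\to-\infty$ and are $O(e^{nt})$ as $t\to+\infty$. Let $E^-(n)$ consist of those which are bounded as $t\to+\infty$ and are $O(e^{-nt})$ as $t\to-\infty$. Put $E^\pm=\bigcup_nE^\pm(n)$.
\end{definition}

Let $Q_s=[s,s+1]\times[0,\pi]$ and $Q_s'=[s-1,s+2]\times[0,\pi]$. For functions vanishing on the sides we have the elliptic estimate
\begin{equation}\label{local}
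\norm u_{W^{2,p}(Q_s)}\le C\big(\norm u_{L^\infty(Q_s')}+\norm{\Delta u}_{L^p(Q_s')}\big).
\end{equation}
For Dirichlet solutions the last term may be dropped, with $C$ independent of $s$. So locally uniform convergence of Dirichlet solutions implies local convergence in $W^{2,p}$, and hence convergence of normal derivatives.

The \emph{Wronskian} of two Dirichlet solutions,
\[
[u,v]=\int_0^\pi(v\,\partial_tu-u\,\partial_tv)\,d\theta,
\]
is independent of $t$. By \eqref{local} it vanishes if $\norm u_{L^\infty(Q'_s)}\norm v_{L^\infty(Q_s')}$ tends to zero at one of the ends.

\section{Estimates for conjugated Green operators and expansions}

Write $\Z^*=\Z\setminus\{0\}$, $p'=p/(p-1)$ and $\delta=1/(2p')$. For $k\in\Z^*$ let
\[
h_k(\zeta,\zeta')=\frac{e^{k(t-t')}}{\pi k}\sin k\theta\,\sin k\theta' .
\]
For $\tau\in\R\setminus\Z^*$, let $\G_\tau$ be the integral operator on $\Sigma$ whose kernel is $\sum_{k>\tau}h_k$ for $t<t'$ and $-\sum_{k<\tau}h_k$ for $t>t'$. Then $\G_0$ is the Dirichlet Green operator of $-\Delta$. When $\tau$ increases past $k\in\Z^*$, the kernel changes by the harmonic function $-h_k$.

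\begin{lemma}\label{greenLemma}
The operator $\G_\tau:e^{\tau t}L^p\to e^{\tau t}L^\infty$ is bounded, and $\G_\tau f$ is the only solution of $-\Delta u=f$ in $e^{\tau t}L^\infty$ which vanishes on the sides. Moreover,
\begin{align}
\norm{e^{-\tau t}\G_\tau f}_\infty&\le C\abs\tau^{-\delta}\norm{e^{-\tau t}f}_p,&&\tau\in\Z+\tfrac12,\label{half}\\
\norm{e^{-nt}\G_{n+1/2}f}_\infty&\le C\abs n^{-\delta}\norm{e^{-nt}f}_{L^1\cap L^p},&&n\in\Z^*.\label{whole}
\end{align}
\end{lemma}

\begin{proof}
The kernel of $e^{-\tau t}\G_\tau e^{\tau t}$ is bounded by $\sum_{k\in\Z^*}\abs k^{-1}e^{-\abs{k-\tau}\abs{t-t'}}$. The $L^{p'}$ norm of this function of $\zeta'$ is at most
\[
C\sum_{k\in\Z^*}\abs k^{-1}\abs{k-\tau}^{-1/p'}<\infty .
\]
For half-integers $\tau$, split the sum into the ranges $\abs{k-\tau}\le\abs\tau/2$, $\abs k\ge2\abs\tau$, and the rest. This bounds it by $C\abs\tau^{-1/p'}\log(2+\abs\tau)$, and H\"older's inequality gives \eqref{half}. For \eqref{whole} the terms $k\ne n$ are treated in the same way. The term $k=n$ has conjugated kernel bounded by $1/\abs n$, and we use the $L^1$ norm.

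The equation and the boundary condition hold for compactly supported $f$. By these bounds and \eqref{local} they hold for all $f$ in the stated spaces. Finally, the $k$th sine coefficient of a harmonic function vanishing on the sides is a combination of $e^{kt}$ and $e^{-kt}$. It cannot be $O(e^{\tau t})$ on $\R$ unless it is zero. This gives uniqueness.
\end{proof}

\begin{lemma}\label{leadLemma}
Let $u\not\equiv0$ be a Dirichlet solution for $t>t_0$ which grows at most exponentially. Then there are $n\in\Z^*$ and $c\ne0$ such that
\[
e^{-ns}u(t+s,\theta)\longrightarrow c\,e^{nt}\sin\abs n\theta\qquad\text{in }W^{2,p}(Q_0)
\]
as $s\to+\infty$. The same holds at the other end, with $s\to-\infty$.
\end{lemma}

\begin{proof}
Let $\chi(t)$ be a cut-off which vanishes for $t\le t_0+1$ and equals one for $t\ge t_1=t_0+2$. Then $f=-\Delta(\chi u)=V\chi u+f_0$, where $f_0\in L^p$ is supported in $t_0+1\le t\le t_1$. Let $\tau_*$ be the infimum of the $\tau$ for which $u=O(e^{\tau t})$ as $t\to+\infty$. By Lemma~\ref{greenLemma}, $\chi u=\G_\tau f$ for every non-integer $\tau>\tau_*$.

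Suppose $\tau_*=-\infty$. For large negative half-integers $\tau$, estimate \eqref{half} lets us absorb the term $V\chi u$, and we obtain $\abs{\chi u}\le Ce^{\tau(t-t_1)}$. Thus $u=0$ for $t>t_1$, which contradicts unique continuation.

So $\tau_*$ is finite. Choose non-integers $\sigma<\tau_*<\tau$ with $\tau-\sigma<\kappa$, such that $(\sigma,\tau)$ contains no integer other than possibly $\tau_*$. By \eqref{Vdecay} we have $f\in e^{\sigma t}L^p$, so $\G_\sigma f=O(e^{\sigma t})$. Hence $\G_\tau f\ne\G_\sigma f$. This forces $\tau_*=n\in\Z^*$ and
\[
\chi u=c\,e^{nt}\sin\abs n\theta+O(e^{\sigma t}),\qquad c\ne0.
\]
Convergence in $W^{2,p}$ follows from \eqref{local} and \eqref{Vdecay}.
\end{proof}

We call $n$ the \emph{exponent} and $c$ the \emph{leading coefficient} of $u$ at that end. The lemma has four consequences for solutions of at most exponential growth.
\begin{enumerate}
\item[(A)] Let $u_1,u_2$ be nonzero Dirichlet solutions for two potentials, with $\dn u_1=m\,\dn u_2$ on one side near the end $x\in\{a,b\}$. Then they have the same exponent there, and $c_1=m(x)c_2$.
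\item[(B)] If $\dn u$ vanishes to infinite order at $a$ or at $b$, then $u=0$.
\item[(C)] If $u,v$ have exponents $n,-n$ and leading coefficients $c,c'$ at the same end, then $[u,v]=\pi ncc'$.
\item[(D)] A Dirichlet solution which is bounded at an end tends to zero there. So $E^\pm(0)=\{0\}$ by admissibility. Each further exponent adds at most one dimension, and thus $\dim E^\pm(n)\le n$.
\end{enumerate}

\begin{lemma}\label{powerLemma}
There is an integer $n_0=n_0(q)$ with the following properties. For half-integers $\abs\tau>n_0$, the operator $\G_\tau V$ has norm at most $1/2$ on $e^{\tau t}L^\infty$. For integers $\abs n>n_0$, the Dirichlet solutions which are $O(e^{nt})$ on all of $\Sigma$ are the multiples of a single solution $e_n$, and
\begin{equation}\label{power}
\norm{e^{-nt}e_n-\sin\abs n\theta}_\infty\le C\abs n^{-\delta}\le1/2 .
\end{equation}
At both ends $e_n$ has exponent $n$ and leading coefficient $1+O(\abs n^{-\delta})$.
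\end{lemma}

\begin{proof}
The first claim follows from \eqref{half}. By \eqref{whole}, the equation $e_n=e^{nt}\sin\abs n\theta+\G_{n+1/2}(Ve_n)$ can be solved by a Neumann series in $e^{nt}L^\infty$. This gives \eqref{power}, which implies the last claim. Given another solution which is $O(e^{nt})$, subtract a multiple of $e_n$ so as to remove the term of exponent $n$ at $-\infty$. The difference $v$ is $O(e^{(n+1/2)t})$ on $\Sigma$. Hence $v=\G_{n+1/2}Vv$, and $v=0$.
\end{proof}

We next obtain $E^+(n)$ from boundary data concentrating at $a$. Fix $n\ge1$ and an $n$-dimensional space $\mathcal F\subset C_0^\infty(0,1)$ on which the map
\begin{equation}\label{moments}
f\mapsto\Big(\int f(t)e^{-lt}\,dt\Big)_{1\le l\le n}
\end{equation}
is injective. Fix one side of $\Sigma$. Let $f^R$ be the boundary function which equals $f(t-R)$ on that side and zero elsewhere. Put
\[
\rho(t)=e^{t/2}+e^{(n+1/2)t},\qquad\norm u_*=\norm{u/\rho}_\infty .
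\]
This norm is finite for $u=P_q(mf^R)$, by \eqref{poisson} and Lemma~\ref{leadLemma} at $-\infty$.

\begin{lemma}\label{compactLemma}
Let $m$ be positive and continuous on $\partial\Omega$. Let $u_k=P_q(mf_k^{R_k})$, where $f_k\in\mathcal F$, $R_k\to+\infty$ and $\norm{u_k}_*$ is bounded. Then a subsequence converges locally uniformly on $\overline\Sigma$ to an element of $E^+(n)$. If $u_k\to0$ locally uniformly, then $\norm{u_k}_*\to0$.
\end{lemma}

\begin{proof}
By \eqref{local}, a subsequence converges to a Dirichlet solution which is $O(\rho)$. It lies in $E^+(n)$ by Lemma~\ref{leadLemma}.

Suppose that the second claim fails. Along a subsequence there are points with $\abs{u_k(t_k,\theta_k)}\ge c\rho(t_k)$, where $c>0$ and $\abs{t_k}\to\infty$.

Assume first that $t_k-R_k\to-\infty$. The translates of $V$ by $t_k$ tend to zero locally in $L^p$. So a subsequence of $u_k(t+t_k,\theta)/\rho(t_k)$ converges to a nonzero harmonic function on $\Sigma$ which vanishes on the sides. It is $O(e^{t/2})$ if $t_k\to-\infty$ and $O(e^{(n+1/2)t})$ if $t_k\to+\infty$. Both contradict the uniqueness in Lemma~\ref{greenLemma}.

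We may therefore assume that $t_k-R_k$ is bounded below. Then \eqref{poisson} gives $\norm{f_k}_\infty\ge c'\rho(R_k)$, while the bound on $\norm{u_k}_*$ gives $\norm{f_k}_\infty\le C\rho(R_k)$. The functions $v_k=u_k(t+R_k,\theta)/\rho(R_k)$ are thus uniformly bounded. Along a subsequence their boundary values converge uniformly to $m(a)f^0$, with $0\ne f\in\mathcal F$. Each $v_k$ differs from the bounded harmonic extension of its boundary value by $\G_0(V(\cdot+R_k)v_k)$. This term tends to zero pointwise, because the kernel lies in $L^{p'}$ and the translates of $\abs V$ tend weakly to zero in $L^p$. Hence the bounded harmonic extension of $f^0$ is $O(e^{(n+1/2)t})$. For $t<0$ that extension equals
\[
\frac1\pi\sum_{l\ge1}\pm\, e^{lt}\sin l\theta\int f(t')e^{-lt'}\,dt',
\]
with signs depending on the chosen side. So the moments \eqref{moments} of $f$ vanish, a contradiction.
\end{proof}

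\begin{proposition}\label{transferProp}
Let $q_1,q_2$ match with multiplier $m$, and let $a\in\overline{\GD}$, $b\in\overline{\GN}$, $a\ne b$. Then $\dim E_j^\pm(n)=n$. There are linear bijections $T:E_1^+\to E_2^+$ and $T':E_1^-\to E_2^-$, mapping $E_1^\pm(n)$ onto $E_2^\pm(n)$, such that
\begin{gather}
\dn u=m\,\dn Tu\ \text{ on }\GN\setminus\{a,b\},\qquad \dn v=m\,\dn T'v\ \text{ on }\GD\setminus\{a,b\},\label{neumann}\\
[Tu,T'v]=[u,v].\label{wronski}
\end{gather}
\end{proposition}

\begin{proof}
Choose a side of $\Sigma$ which lies in $\GD$ for large $t$. For large $R$ consider the $n$-dimensional space of pairs
\[
(u_1,u_2)=\big(P_1f^R,\,P_2(mf^R)\big),\qquad f\in\mathcal F,
\]
normed by $\norm{u_1}_*+\norm{u_2}_*$. By Definition~\ref{matchDef}, $\dn u_1=m\,\dn u_2$ on $\GN\setminus\supp f^R$. Take an Auerbach basis of this space, that is, unit vectors $x_1,\dots,x_n$ with $\norm{\sum c_ix_i}\ge\max\abs{c_i}$.

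By Lemma~\ref{compactLemma}, the basis vectors converge along a sequence $R\to\infty$ to elements of $E_1^+(n)\times E_2^+(n)$. By the second claim of that lemma the limits are linearly independent. Every pair in their span satisfies $\dn u_1=m\,\dn u_2$ on $\GN\setminus\{a,b\}$. If one component vanishes, so does the other, by unique continuation. In view of (D), the span is the graph of a bijection $T:E_1^+(n)\to E_2^+(n)$, and both spaces have dimension $n$. The relation \eqref{neumann} determines $Tu$, so the maps for different $n$ agree. The construction of $T'$ is the same, with data in $\GN$ concentrating at $b$.

If $f$ is supported in $t>0$ and $g$ in $t<0$, Green's formula on $\{t<0\}$ shows that the Wronskian of $P_qf$ and $P_qg$ at $t=0$ equals $-\Lambda_q(f,g)$. For data in $\GD$ and $\GN$ we therefore have $[P_1f,P_1g]=[P_2(mf),P_2(mg)]$ at $t=0$. Passing to the limit gives \eqref{wronski}.
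\end{proof}

Taking $q_1=q_2$, $m=1$ and $\GD=\GN=\partial\Omega$, we see that $\dim E^\pm(n)=n$ for every potential and every pair $a\neq b$.

\begin{definition}
A \emph{dual system} consists of bases $\phi_1,\dots,\phi_{n_0}$ of $E^+(n_0)$ and $\psi_1,\dots,\psi_{n_0}$ of $E^-(n_0)$, and of multiples $\phi_k$ of $e_k$ and $\psi_k$ of $e_{-k}$ for $k>n_0$, such that $[\phi_k,\psi_l]$ is the identity matrix.
\end{definition}

\begin{proposition}\label{expansionProp}
Dual systems exist, and for each of them
\begin{equation}\label{expansion}
G_q(z,w)=\sum_{k\ge1}\psi_k(z)\phi_k(w)\qquad\text{when }t(z)>t(w).
\end{equation}
For $k>n_0$ the $k$th term is bounded by $Ck^{-1}e^{-k(t(z)-t(w))}$.
\end{proposition}

\begin{proof}
Let $f\in C_0^\infty(\Sigma)$, and let $u$ be the Green potential of $f$, so that $-(\Delta+V)u=f$. For $n\ge n_0$ and $\tau=n+1/2$, the function $r_n=(1-\G_\tau V)^{-1}\G_\tau f$ solves the same equation, and
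\begin{equation}\label{remainder}
\abs{r_n}\le Ce^{\tau t}\norm{e^{-\tau t}f}_p .
\end{equation}
So $u-r_n\in E^+(n)$. Let $v\in E^-(n)$. To the right of $\supp f$ the Wronskian $[u,v]$ vanishes, since both functions decay at $+\infty$. By Green's formula it equals $\int fv$ to the left of $\supp f$. There $[r_n,v]=0$, by \eqref{remainder}. Hence
\begin{equation}\label{projection}
[u-r_n,v]=\int_\Sigma fv,\qquad v\in E^-(n).
\end{equation}
As $f$ is arbitrary and the dimensions agree, the Wronskian is nondegenerate on $E^+(n)\times E^-(n)$.

Choose dual bases for $n=n_0$. For $k>n_0$, evaluation at the two ends gives $[E^+(k-1),e_{-k}]=0$ and $[e_k,E^-(k-1)]=0$. By (C),
\begin{equation}\label{norming}
[e_k,e_{-k}]=\pi k\big(1+O(k^{-\delta})\big),
\end{equation}
and this number is nonzero. So $\phi_k=e_k$, $\psi_k=e_{-k}/[e_k,e_{-k}]$ complete a dual system. The bound on the terms follows from \eqref{power} and \eqref{norming}.

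For any dual system, \eqref{projection} says that $u-r_n=\sum_{k\le n}\phi_k\int f\psi_k$. By \eqref{remainder}, $r_n\to0$ to the left of $\supp f$. This proves \eqref{expansion}.
\end{proof}

\section{Proof of the main results}

We first remove the multiplier, then prove the two uniqueness statements, and then construct the counterexamples. We use a common $n_0$ for $q_1,q_2$ and write $e_n^j$ for the solutions of Lemma~\ref{powerLemma}.

\begin{lemma}\label{multLemma}
Let $q_1,q_2$ match with multiplier $m$. Then $m=c$ on $\GD$ and $m=1/c$ on $\GN$ for some constant $c$. In particular $q_1,q_2$ also match with multiplier $1$.
\end{lemma}

\begin{proof}
Take $a,b$ as in Proposition~\ref{transferProp} and $k>n_0$. The function $Te_k^1$ lies in $E_2^+(k)$. By (A) it has exponent $k$ at $-\infty$, so it is a multiple of $e_k^2$. Comparing leading coefficients, and arguing likewise for $T'$, we find
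\begin{equation}\label{Tpower}
Te_k^1=\frac{1+O(k^{-\delta})}{m(b)}\,e_k^2,\qquad T'e_{-k}^1=\frac{1+O(k^{-\delta})}{m(a)}\,e_{-k}^2 .
\end{equation}
Insert this in \eqref{wronski}, use \eqref{norming} and let $k\to\infty$. The result is $m(a)m(b)=1$. By continuity this holds on all of $\overline{\GD}\times\overline{\GN}$.
\end{proof}

From now on matching potentials are taken with $m=1$. For $a\neq b$ put
\[
O_{ab}=\{(z,w)\in\Omega\times\Omega: t(z)>t(w)\}.
\]

\begin{lemma}\label{mixedLemma}
Let $q_1,q_2$ match, and let $a\in\overline{\GD}$, $b\in\overline{\GN}$, $a\ne b$. There is a function $H_{ab}$ on $O_{ab}$ with the following properties.
\begin{enumerate}
\item $H_{ab}(\cdot,w)$ solves $(\Delta+q_1)u=0$ in $\{t>t(w)\}$. It extends continuously by zero to the corresponding open arc of $\partial\Omega$, which contains $a$. On the part of $\GD$ in this arc it has the same normal derivative as $G_2(\cdot,w)$.
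\item $H_{ab}(z,\cdot)$ solves $(\Delta+q_2)u=0$ in $\{t<t(z)\}$. It extends continuously by zero to the corresponding open arc of $\partial\Omega$, which contains $b$. On the part of $\GN$ in this arc it has the same normal derivative as $G_1(z,\cdot)$.
\item $H_{ab}-G_1$ and $H_{ab}-G_2$ are bounded on $O_{ab}\cap(K\times K)$ for every compact $K\subset\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\phi_k,\psi_k)$ be a dual system for $q_1$. By \eqref{wronski} and \eqref{Tpower}, $(T\phi_k,T'\psi_k)$ is a dual system for $q_2$. Thus on $O_{ab}$
\begin{equation}\label{both}
G_1(z,w)=\sum_k\psi_k(z)\,\phi_k(w),\qquad G_2(z,w)=\sum_kT'\psi_k(z)\,T\phi_k(w).
\end{equation}
Define
\[
H_{ab}(z,w)=\sum_k\psi_k(z)\,T\phi_k(w).
\]
By \eqref{power}, \eqref{norming} and \eqref{Tpower}, the terms with $k>n_0$ in all three series are bounded by $Ck^{-1}e^{-k(t(z)-t(w))}$. By \eqref{local} we may take normal derivatives term by term. So (D) and \eqref{neumann} give the first two properties.

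By the same estimates, the $k$th terms of any two of the three series differ by at most $Ck^{-1-\delta}$ on $O_{ab}$ when $k>n_0$. This is summable. The finitely many remaining terms are bounded on $K\times K$.
\end{proof}

\begin{proposition}\label{glueProp}
Let $q_1,q_2$ match. Assume that $\GD,\GN$ interlace, or that there is a contact near which both potentials are smooth up to the boundary. Then $q_1=q_2$.
\end{proposition}

\begin{proof}
\emph{Choice of kernels.} In the first case let $A=\{a_1,a_2\}$ and $B=\{b_1,b_2\}$ be as in Definition~\ref{geomDef}. In the second case let $A=B$ consist of three points: the contact, a point of $\GD$ and a point of $\GN$. Every pair $(a,b)\in A\times B$ with $a\ne b$ lies in $\overline{\GD}\times\overline{\GN}$ or in $\overline{\GN}\times\overline{\GD}$. Matching is symmetric in the two sets, so Lemma~\ref{mixedLemma} provides a kernel $H_{ab}$ for each such pair. We claim that
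\begin{equation}\label{flat}
\begin{aligned}
&\dn\big(H_{ab}(\cdot,w)-G_2(\cdot,w)\big)\ \text{ vanishes to infinite order at }a,\\
&\dn\big(H_{ab}(z,\cdot)-G_1(z,\cdot)\big)\ \text{ vanishes to infinite order at }b.
\end{aligned}
\end{equation}
If the point in question is not the contact, the function vanishes near it. At the contact the function is smooth, by elliptic regularity, and it vanishes on one side. This proves \eqref{flat}.

\emph{The kernels agree.} Fix $w$ and two pairs $(a,b)$, $(a,b')$. The functions $H_{ab}(\cdot,w)$ and $H_{ab'}(\cdot,w)$ are defined on hyperbolic half-planes. The intersection of these is hyperbolically convex, hence connected, and it contains all points of $\Omega$ near $a$. The difference of the two functions is a bounded Dirichlet solution for $q_1$ near $a$. By \eqref{flat} and (B) it vanishes there, and hence on the whole intersection. So $H_{ab}=H_{ab'}$ on $O_{ab}\cap O_{ab'}$. The same argument in the second variable gives $H_{ab}=H_{a'b}$ on $O_{ab}\cap O_{a'b}$.

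Now let $(z,w)\in O_{ab}\cap O_{a'b'}$. With $\beta(x)=\abs{w-x}/\abs{z-x}$, this means $\beta(a)>\beta(b)$ and $\beta(a')>\beta(b')$. We may assume $\beta(a)\ge\beta(a')$. Then $\beta(a)>\beta(b')$, so $a\ne b'$ and $(z,w)\in O_{ab'}$. Consequently $H_{ab}=H_{ab'}=H_{a'b'}$ at $(z,w)$. The kernels therefore define a single function $H$.

\emph{They cover the complement of the diagonal.} Fix $w\in\Omega$. After a M\"obius transformation we may assume $w=0$. Then $H_{ab}(\cdot,0)$ is defined and continuous on
\[
\{z\in\overline\Omega:\abs{z-a}<\abs{z-b}\}=\{z\in\overline\Omega: z\cdot a>z\cdot b\},
\]
where the dot is the Euclidean inner product. Suppose that $z$ lies in none of these sets. Then $z\cdot a\le z\cdot b$ for all $a\in A$, $b\in B$. It follows that $x\mapsto z\cdot x$ is constant on $A\cup B$. In the second case this is immediate, and in the first it holds because the open chords $a_1a_2$ and $b_1b_2$ intersect. Three points of a circle are not collinear, so $z=0$.

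\emph{Conclusion.} The function $u=H(\cdot,w)-G_1(\cdot,w)$ is continuous on $\overline\Omega\setminus\{w\}$, vanishes on $\partial\Omega$, and solves $(\Delta+q_1)u=0$ away from $w$. It is bounded near $w$ by Lemma~\ref{mixedLemma}. The singularity is removable, since $u$ differs from the Newtonian potential of $q_1u\in L^p$ by a bounded harmonic function on a punctured disc. By admissibility $u=0$, that is, $H=G_1$. The same reasoning in the second variable gives $H=G_2$. So $\Delta+q_1$ and $\Delta+q_2$ have the same Dirichlet inverse, and $q_1=q_2$.
\end{proof}

\begin{proposition}\label{twoProp}
Let $q_1,q_2$ match. Assume that $\GD,\GN$ do not interlace and have two contacts $a,b$, and that $q_1$ is not exceptional for $\{a,b\}$. Then $q_1=q_2$.
\end{proposition}

\begin{proof}
Both $a$ and $b$ lie in the closures of both sets. So Proposition~\ref{transferProp} also applies with $\GD$ and $\GN$ interchanged. We obtain two bijections $T,\widetilde T:E_1^+\to E_2^+$. The first preserves normal derivatives on $\GN$ and the second on $\GD$. By (A), both preserve the exponent and the leading coefficient at $-\infty$.

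The hypothesis on $q_1$ says that no nonzero Dirichlet solution is $O(e^{\tau t})$ on $\Sigma$ for a half-integer $\tau$. Imposing $n-1$ linear conditions, we find a nonzero $v_n\in E_1^+(n)$ which is $O(e^{nt})$ at $-\infty$. It does not lie in $E_1^+(n-1)$, since it would then be $O(e^{(n-1/2)t})$. Hence the $v_n$ span $E_1^+$. The function $T^{-1}\widetilde Tv_n-v_n$ lies in $E_1^+(n)$ and is $O(e^{(n+1)t})$ at $-\infty$. It is thus $O(e^{(n+1/2)t})$ on $\Sigma$, and so it vanishes. We conclude that $T=\widetilde T$.

In \eqref{both}, the factors $T\phi_k$ and $T'\psi_k$ now have the same normal derivatives on $\GD$ as $\phi_k$ and $\psi_k$. Let $f,g\in C_0^\infty(\GD)$ be such that $t$ is everywhere larger on $\supp f$ than on $\supp g$. From $P_jf(w)=-\int f\,\dn G_j(\cdot,w)\,ds$ we obtain
\[
\Lambda_{q_1}(f,g)=-\sum_k\int f\,\dn\psi_k\,ds\int g\,\dn\phi_k\,ds=\Lambda_{q_2}(f,g).
\]
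Choose four arcs with disjoint closures inside one arc of $\GD$, and assign them alternately to two new sets. These sets interlace. Since $t$ is monotone along the arc and the forms are symmetric, $q_1$ and $q_2$ match for the new sets. Proposition~\ref{glueProp} applies.
\end{proof}

We turn to non-uniqueness. By the exponent of a solution at a contact we mean its exponent in strip coordinates in which that contact is the end $t=+\infty$.

\begin{proposition}\label{moutardProp}
Let $I,J$ be as in Definition~\ref{geomDef}. Let $u_1,u_2$ be linearly independent solutions of $(\Delta+q)u=0$ which vanish on $I\cup J$ and are locally in $W^{2,p}$ on $\overline\Omega$ minus the contacts. Assume that
\begin{enumerate}
\item on each gap, one of $u_1,u_2$ vanishes;
\item at each contact, $u_1,u_2$ have exponents $n_1,n_2$ with $n_1+n_2\le-1$.
\end{enumerate}
Then there is a non-constant analytic curve $\lambda\mapsto q_\lambda\in L^p(\Omega)$, defined for small $\lambda$, such that $q_0=q$ and $\Lambda_{q_\lambda}f=\Lambda_qf$ on $J$ for all $f\in C_0^\infty(I)$.
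\end{proposition}

\begin{proof}
Let $u_3=P_qf$. The forms $*(u_i\,du_j-u_j\,du_i)$ are closed, so they have primitives $\omega_{ij}$ on $\Omega$. The tangential derivative of $\omega_{ij}$ is $u_i\dn u_j-u_j\dn u_i$. Thus $\omega_{ij}$ is constant on every arc without contacts on which $u_i$ and $u_j$ vanish. We normalize $\omega_{ij}=0$ on $J$.

Near a contact, one side of the strip lies in $J$. As $u_3$ is bounded, \eqref{local} and Poincar\'e's inequality give, with $n_3=0$,
\begin{equation}\label{omega}
\norm{\omega_{ij}}_{W^{2,p}(Q_s)}\le Ce^{(n_i+n_j)s}\qquad\text{for large }s .
\end{equation}
Let $\omega=\omega_{12}$. In the original coordinates, $Q_s$ contributes $O(e^{(2p-2)s}e^{-ps})$ to the $p$th power of the $W^{2,p}$ norm of $\omega$. Since $p<2$, we get $\omega\in W^{2,p}(\Omega)$. Hence
\[
q_\lambda=q+2\Delta\log(1+\lambda\omega)
\]
is an analytic curve in $L^p(\Omega)$, and it is admissible for small $\lambda$. Apply Lemma~\ref{moutardLemma} to $\lambda u_1,u_2,u_3$, with $1+\lambda\omega$ as the primitive for the first two. It shows that
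\[
\widetilde u=u_3+\lambda\,\frac{u_1\omega_{23}+u_2\omega_{31}}{1+\lambda\omega}
\]
solves $(\Delta+q_\lambda)\widetilde u=0$.

The fraction vanishes on $I\cup J$, and by \eqref{omega} it tends to zero at each contact. Let $K$ be a gap on which, say, $u_1=0$. Then $u_1$ and $u_3$ vanish on the arc $J\cup K$, so $\omega_{31}=0$ on $K$, and the fraction vanishes on $K$ too. Therefore $\widetilde u=P_{q_\lambda}f$. Each term of the numerator is a product of two functions vanishing on $J$. So $\dn\widetilde u=\dn u_3$ on $J$.

Suppose that the curve is constant. The terms of order $\lambda$ and $\lambda^2$ give $\Delta\omega=0$ and $\nabla\omega\cdot\nabla\omega=0$. Then $\omega$ is holomorphic or antiholomorphic. It vanishes on $J$, so $\omega=0$ and $u_1\,du_2=u_2\,du_1$. Hence $u_2/u_1$ is constant on an open set, and unique continuation contradicts linear independence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LpThm}]
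Part 1 is contained in Proposition~\ref{glueProp}.

For part 2, suppose first that there are two gaps. Take $u_i=P_qf_i$, where $f_i\neq0$ is smooth and supported in the interior of the $i$th gap. Suppose next that there is one gap and one contact $a$. Let $u_1$ span $E^+(1)$, with any $b\ne a$. By (D) it is regular at $b$. Let $u_2=P_qf_2$, with $f_2\ne0$ smooth and supported in the interior of the gap. Imposing finitely many linear conditions on $f_2$, we can make the exponent $n_2$ at $a$ as negative as we wish. In both cases Proposition~\ref{moutardProp} applies.

In part 3, a non-exceptional potential is determined by Proposition~\ref{twoProp}. Let $q$ be exceptional. After interchanging $a$ and $b$ if necessary, there is a Dirichlet solution $u_1\ne0$ which is $O(e^{(n+1/2)t})$ for some $n\ge0$. Then $u_1\in E^+(n)$, so $n\ge1$, and $u_1=O(e^{(n+1)t})$ at $-\infty$. Evaluation at $-\infty$ gives $[u_1,E^-(n)]=0$. Since $E^+(n)$ and $E^-(n)$ have equal dimension, there is a nonzero $u_2\in E^-(n)$ with $[E^+(n),u_2]=0$.

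The space $E^+(n)$ contains solutions with each of the exponents $1,\dots,n$ at $+\infty$. By (C), the exponent of $u_2$ there is at most $-n-1$. So the second hypothesis of Proposition~\ref{moutardProp} holds at both contacts. The two solutions are independent because $E^+\cap E^-=\{0\}$. That proposition completes the proof.

If $q$ is real, all these solutions can be chosen real, and $q_\lambda$ is then real for real $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smoothThm}]
Uniqueness is contained in Proposition~\ref{glueProp}. If there are two gaps, the solutions $u_1,u_2$ above are smooth on $\overline\Omega$, and hence so is $q_\lambda$.

If there is exactly one contact $a$, they are smooth on $\overline\Omega\setminus\{a\}$. All derivatives of $V$ are bounded, so elliptic estimates give \eqref{omega} for $\omega$ in every $C^l$ norm. In the original coordinates this reads
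\[
\abs{\nabla^l\omega(z)}\le C_l\abs{z-a}^{-n_1-n_2-l}.
\]
Choosing $n_1+n_2\le-k-3$ gives $\omega\in C^{k+2}(\overline\Omega)$ and $q_\lambda\in C^k(\overline\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{condThm}]
Let $m\in W^{2,p}(\Omega)$ be positive. The conductivities $\gamma$ and $m^2\gamma$ have the same potential if and only if $\nabla\cdot(\gamma\nabla m)=0$. In that case $u\mapsto u/m$ takes solutions for $\gamma$ to solutions for $m^2\gamma$, and
\begin{equation}\label{gaugeDN}
\Lambda_{m^2\gamma}f=m\,\Lambda_\gamma(mf)-\gamma mf\,\dn m .
\end{equation}
This proves the invariance under \eqref{gauge} for disjoint sets.

Let $\gamma_1,\gamma_2$ have the same data, and put $m=\sqrt{\gamma_2/\gamma_1}$. By Lemma~\ref{multLemma}, $m=c$ on $\GD$, $m=1/c$ on $\GN$, and the potentials match. Suppose that the sets interlace, or that they have two contacts, or that they have one contact and the conductivities are smooth. Propositions \ref{glueProp}, \ref{twoProp} and \ref{excProp} then give $q_1=q_2$. So $m$ satisfies \eqref{gauge}.

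Assume \eqref{cover}. Then the sets interlace or have two contacts, and their closures meet, so $c=1$. If the closures cover $\partial\Omega$, then $m=1$ on $\partial\Omega$ and hence in $\Omega$. If the sets overlap, \eqref{gaugeDN} gives $\dn m=0$ on $\GD\cap\GN$. Unique continuation for $\sqrt{\gamma_1}\,(m-1)$ again gives $m=1$.

If \eqref{cover} fails, take for $m$ the solution with boundary value $1+\varepsilon f$, where $f\neq0$ is real, smooth and supported off $\overline{\GD}\cup\overline{\GN}$, and $\varepsilon$ is small. This is a nontrivial gauge transformation.

Finally, suppose that the sets do not interlace and have at most one contact. Let $q_\lambda$ be the real curve constructed above through the potential $q$ of $\gamma$. For small real $\lambda$, the function $h_\lambda=P_{q_\lambda}(\sqrt\gamma|_{\partial\Omega})$ is close to $\sqrt\gamma$ in $W^{2,p}$, so $h_\lambda^2$ is a conductivity. It has the same boundary values and the same data as $\gamma$. If $q_\lambda\ne q$, it is not gauge equivalent to $\gamma$. It is smooth when $\gamma$ is smooth and there is no contact.
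\end{proof}

\section{Appendix 1: The iterated Moutard transformation}

The following formula is classical \cite{AN,TT}. We verify it at the regularity used above. Here $*dx=dy$, $*dy=-dx$ and $\{f,g\}=f_xg_y-f_yg_x$.

\begin{lemma}\label{moutardLemma}
Let $u_1,u_2,u_3\in W^{2,p}_{\rm loc}(\Omega)$ solve $(\Delta+q)u=0$, and let $d\omega_{ij}=*(u_i\,du_j-u_j\,du_i)$. Suppose that $\omega=\omega_{12}$ has no zeros, and put $U=u_1\omega_{23}+u_2\omega_{31}+u_3\omega_{12}$. Then
\[
(\Delta+q+2\Delta\log\omega)(U/\omega)=0 .
\]
\end{lemma}

\begin{proof}
All the functions lie in the algebra $W^{2,p}_{\rm loc}$, so the product rule applies. The definition gives
\[
\Delta\omega=-2\{u_1,u_2\},\qquad \nabla f\cdot\nabla\omega_{jk}=u_k\{f,u_j\}-u_j\{f,u_k\}.
\]
Let the sums below run over the cyclic permutations $(i,j,k)$ of $(1,2,3)$, and put $S=\sum u_i\{u_j,u_k\}$. For such permutations $\nabla u_i\cdot\nabla\omega_{jk}=S-u_i\{u_j,u_k\}$. Also $\nabla u_i\cdot\nabla\omega=\frac12u_i\Delta\omega$ for $i=1,2$. Since $\sum u_i\nabla\omega_{jk}=0$, we have $\nabla U=\sum\omega_{jk}\nabla u_i$. Therefore
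\[
\Delta U=-qU+2S,\qquad \nabla U\cdot\nabla\omega=\tfrac12U\Delta\omega+\omega S .
\]
The terms containing $S$ cancel in $\Delta(U/\omega)$, which leaves
\[
\Delta\frac U\omega=-\Big(q+2\frac{\Delta\omega}\omega-2\frac{\nabla\omega\cdot\nabla\omega}{\omega^2}\Big)\frac U\omega .\qedhere
\]
\end{proof}

\section{Appendix 2: Exceptional potentials}\label{excSection}

\begin{proof}[Proof of Proposition~\ref{excProp}]
\emph{Conductivities.} We use the similarity principle of Bers and Vekua \cite{Bers,Vek}. Let $h=\sqrt\gamma$, and let $u$ be a Dirichlet solution which is $O(e^{\tau t})$ with $\tau\in\Z+\frac12$. We may take $u$ real. In any conformal coordinate the function $F=\partial u-u\,\partial\log h$ satisfies $\overline\partial F=-(\partial\log h)\overline F$.

In the disc this gives $\overline\partial F=\mu F$, with $\abs\mu\le\abs{\partial\log h}\in L^r$ and $r=2p/(2-p)>2$. Let $\sigma_0$ be the Cauchy transform of $\mu$, and put $\sigma(z)=\sigma_0(z)+\overline{\sigma_0(1/\overline z)}$. Then $\sigma\in W^{1,r}(\Omega)$ is bounded, it is real on $\partial\Omega$, and $\overline\partial\sigma=\mu$. Hence
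\[
g=e^{-\sigma}(\partial_\zeta u-u\,\partial_\zeta\log h)
\]
is holomorphic in $\Sigma$. It lies in each $W^{1,p}(Q_s)$ and has purely imaginary trace on both sides. By reflection it extends to an entire function of period $2\pi i$, say $g=\sum_{k\in\Z}c_ke^{k\zeta}$. By \eqref{local}, $\norm g_{L^1(Q_s)}\le Ce^{\tau s}$ for all real $s$. As $\tau\notin\Z$, every $c_k$ vanishes. So $u/h$ is constant, and $u=0$.

\emph{Genericity.} By Lemma~\ref{greenLemma}, $q$ is exceptional exactly when $1$ is an eigenvalue of $\G_\tau V$ on $e^{\tau t}L^\infty$ for some half-integer $\tau$. If $q$ is not admissible, this happens for $\tau=1/2$. The operator $\G_\tau V$ is compact. Indeed, by the proof of Lemma~\ref{greenLemma} it is a norm limit of operators with finitely many terms $h_k$ and with $V\in C_0^\infty$, and these are compact by the Arzel\`a--Ascoli theorem. By \eqref{half}, only finitely many $\tau$ need to be considered on a bounded set of potentials. This gives openness. For density, observe that $sq$ is admissible and non-exceptional for all but finitely many $s\in[0,1]$.

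\emph{An example.} After a M\"obius transformation we may assume that the angle $\alpha$ between $a$ and $b$ is less than $\pi/2$. Let $u_0\in L^p(\Omega)$ be the harmonic Poisson kernel with pole at $a$, and for real $\lambda$ put
\[
u_\lambda=u_0+\lambda(-\Delta-\lambda)^{-1}u_0 ,
\]
using the Dirichlet resolvent. This function solves $(\Delta+\lambda)u=0$, vanishes on $\partial\Omega\setminus\{a\}$, is $O(\abs{z-a}^{-1})$, and is smooth near $b$.

A Dirichlet eigenfunction $\varphi$ with eigenvalue $\lambda_k$ satisfies $\lambda_k\int\varphi u_0=-\dn\varphi(a)$. So the meromorphic function $\lambda\mapsto\dn u_\lambda(b)$ has residue $\sum\dn\varphi(a)\,\dn\varphi(b)$ at $\lambda_k$, the sum being over a real orthonormal basis of the eigenspace. At the first eigenvalue of the disc the residue is positive. At the second it is a positive multiple of $\cos\alpha>0$. Hence $\dn u_\lambda(b)=0$ for some $\lambda$ strictly between the two. For this value $u_\lambda=O(\abs{z-b}^2)$ near $b$. The constant potential $\lambda$ is therefore admissible and exceptional, with $\tau=3/2$.
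\end{proof}

\end{document}
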